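# Gaussian comparison for random matrices from nearly logarithmically many random bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spectrum of a sum of small independent random matrices is close to that of the Gaussian matrix with the same mean and covariance. This paper shows that the comparison requires almost no randomness. We construct one explicit generator, with seed length $\log(nd)\cdot(\log\log(nd))^{O(1)}$, that serves every sum of $n$ small independent $d\times d$ matrices. The spectrum of the pseudorandom sum agrees with the Gaussian spectrum to leading order in Hausdorff distance, including extreme eigenvalues and gaps. The generator does not read the matrices, and no freeness is assumed. The seed length is optimal up to the iterated logarithms, whereas bounded independence uses order $\log^2(nd)$ bits.

The main ingredient is a comparison between a Gaussian matrix and one whose covariance has been resampled with very little independence. Applications include sparse subspace embeddings with the sharp Gaussian distortion and a nearly logarithmic seed, and an almost-polynomial-time deterministic algorithm for the logarithmic-order moments of any Gaussian matrix.

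## 1. Main results

Brailovskaya & van Handel [BvH] and Tropp [T] reduce the spectral analysis of an independent sum to that of a Gaussian matrix. Unlike the matrix Bernstein inequality, this reduction finds the correct leading constant. In several of its applications, such as sketching, expanders and sparse Hamiltonians, randomness is itself a cost. Indeed, [T, Sec. 3.2] is motivated by the search for matrices that imitate a Gaussian spectrum with fewer random bits.

We determine how many bits the general comparison principle needs, up to iterated logarithms.

### 1.1. The independent sum model

Let $p$ be a large power of two, and let $n,d\le 2^p$. Consider functions $W_1,\dots,W_n$ from $\{0,1\}^p$ to the real or complex self-adjoint $d\times d$ matrices, and set
$$Y(x)=\sum_{i=1}^n W_i(x_i).$$
Write $Y$ for this matrix when the *symbols* $x_i$ are independent and uniform. Let $R$ be a uniform bound on $\|W_i-\mathbb EW_i\|$. The case to keep in mind is $p\asymp\log(nd)$.

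### 1.2. The Gaussian proxy

Let $Z$ be the Gaussian self-adjoint matrix with the mean and covariance of $Y$. Its weak variance and its *mean spectrum* are
$$\sigma_*^2=\sup_{\|u\|=1}\operatorname{Var}[u^*Zu],\qquad \mathsf S(Z)=\{\mathbb E\lambda_j(Z):1\le j\le d\}.$$
By Gaussian concentration, the spectrum $\operatorname{sp}(Z)$ is within $O(\sigma_*\sqrt p)$ of $\mathsf S(Z)$ in the Hausdorff distance $d_{\rm H}$, except with probability $e^{-p}$.

### 1.3. Comparison: Spectrum of a pseudorandom sum

**Theorem 1.1 (Comparison: Spectrum from a short seed).** There is a generator $G_p$ that maps a seed of $O(p\log^{14}p)$ bits to $2^p$ symbols, each computable in time $\operatorname{poly}(p)$, with the following property. Let $\widehat Y=Y(G_p(\text{seed}))$ for a uniform seed. For every $\varepsilon>0$, every $p\ge C_\varepsilon$, and every model as in Section 1.1,
$$\mathbb P\Big\{d_{\rm H}\big(\operatorname{sp}(\widehat Y),\mathsf S(Z)\big)>\varepsilon\,\mathbb E\|Z\|+C_\varepsilon\big(\sigma_*\sqrt p+Rp^{C_1}\big)\Big\}\le e^{-p}.$$
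The constant $C_1$ is universal, and $C_\varepsilon$ depends only on $\varepsilon$.

The same bound therefore controls $|\lambda_{\max}(\widehat Y)-\mathbb E\lambda_{\max}(Z)|$, and likewise the minimum eigenvalue.

#### 1.3.1. Remarks

At least $p$ seed bits are necessary. Take $d=1$, $n=2^p$, and $W_i=\pm n^{-1/2}$ according to the first bit of $x_i$, with the signs aligned to one output of the generator. That output gives $\widehat Y=\sqrt n$, so its probability must be at most $e^{-p}$.

The theorem does not improve the error terms of [BvH, T] for fully independent sums. Its accuracy is macroscopic, and $R$ carries a larger power of $p$. We have not optimized $C_1$, $C_\varepsilon$, or the exponent $14$.

#### 1.3.2. Example: Signed graphs

Put independent signs on the edges of a $\Delta$-regular graph with $N$ vertices. Then $R=1$ and $\sigma_*^2\le2$. By [BaH],
$$\mathbb E\|Z\|\le(2+\varepsilon)\sqrt\Delta+C_\varepsilon\sqrt{\log N}.$$
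Index the summands by all pairs of vertices. Theorem 1.1 then gives a single explicit list of $N^{O((\log\log N)^{14})}$ sign patterns. For *every* such graph with $\Delta\ge(\log N)^C$, all but a $1/N$ fraction of the patterns give spectral norm at most $(2+o(1))\sqrt\Delta$.

### 1.4. Comparison: Moments

The generator also preserves high moments, even when $\sigma_*\sqrt p$ is comparable with $\mathbb E\|Z\|$. Write $\operatorname{tr}=d^{-1}\operatorname{Tr}$ and $\|M\|_q=(\mathbb E\operatorname{tr}|M|^q)^{1/q}$.

A *test polynomial* is a nonconstant real polynomial $\psi$ with $\psi\ge1$ on $\mathbb R$. Its degree $D$ is even. For a fixed $\kappa\ge1$, an *admissible order* is an even integer $P\in[p/\kappa,\kappa p]$. The seed of $G_p$ has an outer part and an inner part.

**Theorem 1.2 (Comparison: Moments from a short seed).** Suppose that
$$\mathbb E\|Z\|+\sigma_*\sqrt p+Rp^{C_1}\le1.\tag{1.1}$$
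All but an $e^{-2p}$ fraction of the outer seeds have the following property. For every test polynomial $\psi$ and admissible order $P$, if $p\ge C(\psi,\kappa)$, then
$$\Big|\log\|\psi(\widehat Y)\|_P-\log\|\psi(Z)\|_P\Big|\le\frac{C(\psi,\kappa)}{\log p}.$$
The first norm averages over the inner seed only.

### 1.5. Related work

**Universality.** Theorem 1.1 derandomizes, at leading order, the spectrum comparison [BvH, Thm. 2.6] and, for summands of small norm, the eigenvalue comparison [T, Thm. 1.1]. It can be combined with any bound for the Gaussian proxy, such as those of [BBvH, BKNPW]. Van Werde & Sanders [VS] extend universality to Markov dependence.

**Derandomized matrix concentration.** The standard way to save randomness in a moment argument is to use $O(p)$-wise independent symbols, which costs $O(p^2)$ bits. Expander walks [GLSS] and matrix samplers [XZ, CW] approximate the mean of a bounded matrix function, but they do not locate the spectrum of the fluctuation. Pessimistic estimators [WX] find an outcome that obeys the matrix Chernoff bound.

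The closest work is by Wang, Lau & Zhou [WLZ], who find outcomes obeying the free-probability bounds in deterministic polynomial time. Their algorithms read the matrices, and their guarantees are sharp when the model is nearly free. Our generator is oblivious and needs no freeness, but enumerating its seeds takes slightly more than polynomial time.

**Methods.** Gradually increasing independence comes from Kane, Meka & Nelson [KMN] and Celis et al. [CRSW]. Gopalan, Kane & Meka [GKM] alternate hashing with alphabet reduction to treat scalar sums, and our construction follows their outline. Their analysis rests on the factorization of the characteristic function, which is unavailable for matrix sums. Section 4 supplies the replacement.

Fock space operators are used for matrix concentration in [BKNPW]. Extremal inequalities for polynomials are used, in a different way, in [CGTV].

### 1.6. Notation

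Put $\Lambda=\log_2p$. An unsubscripted norm is the spectral norm, and $\|\cdot\|_{\rm F}$ is the Frobenius norm. Constants $C$ may depend on $\psi$, on $\kappa$, and on the bound $b$ introduced below. We take $p$ large in terms of these quantities. The constants $C_0$ and $C_1$ are universal.

## 2. Gaussian random matrices

### 2.1. Covariances

A *covariance* is a tensor $\Sigma=\sum_iA_i\otimes A_i$ with self-adjoint $A_i$. Covariances are ordered as quadratic forms. With independent standard normal variables $g_i$, define
$$X_\Sigma=\sum_ig_iA_i,\qquad \Phi_\Sigma(U)=\sum_iA_iUA_i,\qquad\sigma^2(\Sigma)=\|\Phi_\Sigma(I)\|.$$
The map $\Sigma\mapsto\Phi_\Sigma$ extends linearly to differences of covariances. On every Schatten class, $\Phi_\Sigma$ has norm at most $\sigma^2(\Sigma)$, also after tensoring with an identity map.

Each eigenvalue of $Z$, and also $\|Z\|$, is a $\sigma_*$-Lipschitz function of the $g_i$. Its deviation from its mean therefore has $L^q$ norm $O(\sigma_*\sqrt q)$. Hölder's inequality gives
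$$\big|\|\psi(B)\|_P-\|\psi(B')\|_P\big|\le C(\psi)\,(1+\|B\|_{DP}+\|B'\|_{DP})^{D-1}\|B-B'\|_{DP}.\tag{2.1}$$

### 2.2. Sums of products

The next estimate goes back to Buchholz [B].

**Fact 2.1 (Row–column bound).** Consider a product of matrices, summed over indices $\alpha_1,\dots,\alpha_j$. Suppose that $\alpha_a$ first appears in a factor $F_a(\alpha_a)$ and last appears in a later factor $G_a(\alpha_a)$. Suppose that every other factor is a contraction, depending only on indices whose first and last appearances surround it. Then the sum has norm at most
$$\prod_a\Big\|\sum_\alpha F_a(\alpha)F_a(\alpha)^*\Big\|^{1/2}\Big\|\sum_\alpha G_a(\alpha)^*G_a(\alpha)\Big\|^{1/2}.$$

*Proof.* Give each index its own tensor factor between its first and last appearances. The sum is then a product of block rows $(F_a(\alpha))_\alpha$, block columns $(G_a(\alpha))_\alpha$, and block-diagonal contractions. ∎

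With Wick's formula, this gives $\|X_\Sigma\|_q\le\sigma(\Sigma)\sqrt q$ for even $q$.

**Lemma 2.2 (Bounded independence).** Let $V_i$ be centered, $k$-wise independent, self-adjoint contractions with $\|\sum_i\mathbb EV_i^2\|\le\mu$. Fix a partition of $\{1,\dots,k\}$ into $j$ blocks. Sum $\mathbb E\operatorname{tr}V_{i_1}\cdots V_{i_k}$ over the tuples with exactly this pattern of coincidences. The result is zero if some block is a singleton. Otherwise its modulus is at most $(j\mu)^j$.

*Proof.* Centering gives the first claim. For the second, use an independent copy of the family $(V_i)$ for each block, which does not change the sum. Color the indices independently and uniformly with $j$ colors. The sum over distinct indices is $j^j$ times the expected sum in which block $a$ ranges over color $a$. Apply Fact 2.1, including the sample point in each index. ∎

## 3. Applications

### 3.1. Sparse dimension reduction: Short seeds

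A real *SparseStack* $\Pi\in\mathbb R^{k\times N}$ has $\zeta$ blocks of $k/\zeta$ rows. In each block, each column has one entry $\pm\zeta^{-1/2}$, with uniform position and sign. The sparsity of such embeddings is studied in [NN, CDDR, T, H]. Here we reduce their randomness. Assume that $k/\zeta$ is a power of two.

**Theorem 3.1 (SparseStack: Gaussian distortion).** There is a universal constant $C$ such that the following holds for every $\varepsilon>0$ and all large $N$. Let $d\le k\le N$ and $\zeta\ge(\log N)^C$. One can generate $\Pi$ from $O(\log N\,(\log\log N)^{14})$ bits so that, for each $U\in\mathbb R^{N\times d}$ with orthonormal columns, with probability at least $1-1/N$,
$$1-\sqrt{d/k}-\varepsilon\le s_{\min}(\Pi U)\le s_{\max}(\Pi U)\le1+\sqrt{d/k}+\varepsilon.$$

*Proof.* Take $p\in[4\log_2N,8\log_2N]$, and assign one symbol to each pair of a block and a column. Apply Theorem 1.1 to
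$$\begin{bmatrix}0&\Pi U\\(\Pi U)^*&I_d\end{bmatrix}.$$
The proxy replaces $\Pi U$ by $k^{-1/2}G$, where $G$ has independent standard normal entries. We have $R\le\zeta^{-1/2}$, $\sigma_*\le k^{-1/2}$, and $\mathbb E\|Z\|\le3$. The Hausdorff error is thus arbitrarily small.

The top $d$ eigenvalues of the block matrix are $\frac12(1+\sqrt{1+4s^2})\ge1$, where $s$ runs over the singular values. The others are nonpositive. The expected singular values of $k^{-1/2}G$ lie in $[1-\sqrt{d/k},1+\sqrt{d/k}]$, and their standard deviations are at most $k^{-1/2}$ [DS]. The inverse of $s\mapsto\frac12(1+\sqrt{1+4s^2})$ is uniformly continuous, so the result follows. ∎

### 3.2. Gaussian moments: Deterministic evaluation

A comparison theorem leaves the task of evaluating the proxy. At order $P\asymp\log(nd)$, summing Wick's formula takes time $(nd)^{O(\log(nd))}$. The next result lowers the exponent to $O((\log\log(nd))^{14})$, with no hypothesis on the coefficients.

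**Theorem 3.2 (Gaussian moments).** Fix $\varepsilon>0$. Let $Z=A_0+\sum_{i=1}^ng_iA_i$ have rational self-adjoint coefficients, and let $P\ge\log_2(2nd)$ be even. Then $\|Z\|_{2P}$ can be computed within a factor $1+\varepsilon$ in deterministic time $2^{O(P\log^{14}P)}$ times a polynomial in the input length.

*Proof.* We may assume that $P$ is large. Take $p\in[4P,8P]$. Replace each $g_i$ by the normalized sum of $2^{p/2}$ signs. The proxy is still $Z$, and $R\le2^{-p/4}\max_{i\ge1}\|A_i\|$.

Since $d\le2^P$, the quantity $\|Z\|_{2P}$ is comparable with $(\mathbb E\|Z\|^{2P})^{1/2P}$. It therefore dominates the left side of (1.1) up to a universal constant. Rescale, and apply Theorem 1.2 with $\psi(x)=1+Mx^2$ for a large constant $M=M(\varepsilon)$. The median of $\|\widehat Y\|_{2P}$ over outer seeds has the required accuracy, and we compute it by enumeration. ∎

## 4. Comparison for a resampled covariance: Proof

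For a power of two $\nu\in[\Lambda^{13},p]$, set
$$m=2^{4\nu},\qquad k=2p\Lambda^{12}/\nu,\qquad L=2^{\nu/\Lambda^{11}}.\tag{4.1}$$

**Theorem 4.1 (Comparison: Resampled covariance).** Let $A$ be self-adjoint with $\|A\|\le2$. Let $(\Sigma(s))_{s\in\Omega}$ be a finite family of covariances with $\sigma(\Sigma(s))\le L$, whose average $\Sigma$ satisfies $\sigma^2(\Sigma)\le2$. Draw $k$-wise independent uniform points $t_1,\dots,t_m\in\Omega$, and put $\Sigma'=m^{-1}\sum_a\Sigma(t_a)$.

There is an event of probability at least $1-3e^{-3p}$ on which $\sigma^2(\Sigma')\le\sigma^2(\Sigma)+2^{-\nu}$ and
$$\Big|\log\|\psi(A+X_{\Sigma'})\|_P-\log\|\psi(A+X_\Sigma)\|_P\Big|\le C\Lambda^{-2}.$$
The last bound holds for every test polynomial and admissible order with $\|X_\Sigma\|_{DP}\le b$, provided that $p\ge C$. Here $C=C(\psi,\kappa,b)$.

### 4.1. Overview of the proof

The moment in question has degree of order $p$ in the sample, while $k$ may be as small as $2\Lambda^{12}$. Moment matching is therefore unavailable.

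Wick's formula expresses the moment through chords on a cycle. We treat long and short chords differently.

- Long chords cannot distinguish $\Sigma$ from $\Sigma'$, because $\Phi_\Sigma$ and $\Phi_{\Sigma'}$ are close.
- Short chords can be moved into a weak auxiliary Gaussian field that decorrelates quickly around the cycle.
- The moment is essentially a low-degree polynomial in the covariance of that field. This fact involves only short arcs of the cycle, so $k$-wise independence suffices. The Remez inequality then lets us change this covariance at small cost.

Throughout, $E=\Sigma'-\Sigma$.

### 4.2. Step 1: The good event

Let $f$ be a centered self-adjoint matrix function on $\Omega$, with dimension at most $4^p$ and norm at most $2L^2$. Lemma 2.2 and Markov's inequality give
$$\mathbb P\Big\{\Big\|m^{-1}\sum_af(t_a)\Big\|>2^{-\nu}\Big\}\le4^p(2L^2k^22^{-\nu})^k\le2^{-p\Lambda}.\tag{4.2}$$
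Each $\Phi_{\Sigma(s)}$ is self-adjoint for the Frobenius inner product. Hence, except with probability $2e^{-3p}$,
$$\|\Phi_E(I)\|\le2^{-\nu}\quad\text{and}\quad\|\Phi_E\|_{{\rm F}\to{\rm F}}\le2^{-\nu}.\tag{4.3}$$

A *diagram* is a word whose positions either hold $A$ or are joined in pairs by chords of type $\Sigma$, $\Sigma'$ or $E$. To evaluate it, insert each chord's tensor at its two endpoints and multiply.

A *window* is a diagram that may also have loose ends of type $\Sigma$ or $\Sigma'$. Fix representations of these two covariances as $\sum_iA_i\otimes A_i$. A loose end holds a coefficient $A_i$ with a free index $i$. Thus a window defines a tensor $M$, with two matrix indices and one index for each loose end.

**Lemma 4.2 (Windows).** Except with probability $e^{-3p}$, every window with $x\le k$ positions and $j$ chords of type $E$ satisfies
$$\|M\|_{\rm F}\le e^{2p}L^{3x}m^{-j/2}.\tag{4.4}$$

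*Proof.* Join the window to its mirror image along the loose ends. The trace of the resulting diagram is $\|M\|_{\rm F}^2$. It has at most $k$ chords, of which $2j$ have type $E$.

Give each chord of type $\Sigma'$ or $E$ an independent uniform label $a\in\{1,\dots,m\}$, and replace it by $\Sigma(t_a)$ or $\Sigma(t_a)-\Sigma$, respectively. Averaging over the labels recovers the diagram. By Fact 2.1, each labeled trace has modulus at most $d(2L)^{2x}$. Its expectation vanishes if some $E$-chord has a label that no other chord uses.

Reveal the labels of the $E$-chords last. For a nonzero expectation, at least $j$ of them must repeat an earlier label. This has probability at most $\binom{2j}{j}(k/m)^j$. Therefore
$$\mathbb E\|M\|_{\rm F}^2\le d(2L)^{2x}(4k/m)^j.$$

There are at most $(6x)^x$ windows with $x\ge1$ positions. Apply Markov's inequality with the factor $e^{3p}(12x)^x$, take a union bound, and use $12k\le L$. The empty window satisfies (4.4) trivially. ∎

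For the rest of this section, fix a sample that satisfies (4.3) and (4.4).

### 4.3. Step 2: A static field and a fast field

Set
$$\delta=\Lambda^{-2},\qquad\ell_0=p\Lambda^2/\nu,\qquad\theta=e^{-\delta/(2\ell_0)},\qquad K(\ell)=\frac{\theta^\ell+\theta^{P-\ell}}{1+\theta^P}.$$
For $0\le\ell<P$, write $|\ell|=\min(\ell,P-\ell)$. Then $\theta^{|\ell|}\le K(\ell)\le\min(1,2\theta^{|\ell|})$. In particular,
$$(1+\delta)K(\ell)\ge1\quad\text{when }|\ell|\le\ell_0.\tag{4.5}$$

Given covariances $\Sigma_0$ and $\Sigma_1$, place jointly Gaussian matrices $B_1,\dots,B_P$ at the *sites* of a cycle. Each has mean $A$, and the covariance between $B_j$ and $B_{j+\ell}$ is $\Sigma_0+K(\ell)\Sigma_1$. We call $\Sigma_0$ the static covariance and $\Sigma_1$ the fast covariance. Define
$$F(\Sigma_0,\Sigma_1)=\mathbb E\operatorname{tr}\psi(B_1)\cdots\psi(B_P).$$
Note that $F(\Sigma_0,0)=\|\psi(A+X_{\Sigma_0})\|_P^P$.

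We only use pairs with $\Sigma_0+\Sigma_1\preceq3(\Sigma+\Sigma')$. Put
$$a=1+\|A+X_{3(\Sigma+\Sigma')}\|_{DP}\le C\sqrt p.$$

**Proposition 4.3 (Derivatives).** We have $F\ge1$. The derivative in a direction $(\Delta_0,\Delta_1)$ has the form
$$\partial\log F=\frac P2\sum_{\ell=0}^{P-1}c_\ell\big(\Delta_0+K(\ell)\Delta_1\big),\tag{4.6}$$
where the $c_\ell$ are linear functionals with these properties.

1. If $\Delta$ is a covariance and $\ell\ne0$, then $c_\ell(\Delta)\ge0$.
2. If $\Delta$ is a covariance, then $|c_0(\Delta)|\le Ca^{D-2}\sigma^2(\Delta)$.
3. For every $\ell$, we have $|c_\ell(E)|\le p^C2^{-2\nu|\ell|/P}$.

*Proof.* Write $\Sigma_1=\sum_{i\le N}A_i\otimes A_i$. Let $\Gamma$ be the Mehler operator on $L^2$ of the standard Gaussian measure on $\mathbb R^N$. It multiplies Hermite polynomials of degree $j$ by $\theta^j$, so it is positive and of trace class.

The cyclic product of $P$ Mehler kernels, divided by $\operatorname{Tr}\Gamma^P$, is the density of a centered Gaussian sequence $\xi^1,\dots,\xi^P$. Its covariance at distance $\ell$ is $(\theta^\ell+\theta^{P-\ell})(1-\theta^P)^{-1}I$. This follows by writing each coordinate as the sum of a creation and an annihilation operator. We can thus take $B_j=B(\xi^j)$, where
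$$B(\xi)=A+X_{\Sigma_0}+\sqrt{\frac{1-\theta^P}{1+\theta^P}}\ \sum_i\xi_iA_i.$$

Introduce the trace $\tau=\mathbb E\otimes\operatorname{tr}\otimes\operatorname{Tr}/\operatorname{Tr}\Gamma^P$, with the expectation over $X_{\Sigma_0}$. Write $\|\cdot\|_{q,\tau}$ for its $L^q$ norms. For a matrix polynomial $Q(\xi)$, put $[Q]=\Gamma^{1/2}Q\Gamma^{1/2}$. This operator is of trace class, and
$$\tau([Q_1]\cdots[Q_P])=\mathbb E\operatorname{tr}Q_1(\xi^1)\cdots Q_P(\xi^P).$$
Since $P$ is even, Hölder's inequality on the right side gives
$$\|[Q]\|_{P,\tau}\le\|Q(\xi^1)\|_P\quad\text{for self-adjoint }Q.\tag{4.7}$$
The operator $T=[\psi(B)]$ satisfies $T\succeq I\otimes\Gamma$. Hence $F=\tau(T^P)\ge1$.

Gaussian interpolation and cyclic symmetry give (4.6), with
$$F\,c_0(H\otimes H)=\tau\big([\partial_H^2\psi(B)]\,T^{P-1}\big),\qquad F\,c_\ell(H\otimes H)=\tau\big(VT^{\ell-1}VT^{P-\ell-1}\big).$$
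Here $V=[\partial_H\psi(B)]$. Property 1 follows because $V$ is self-adjoint and $T$ is positive.

For property 2, contract the second derivative of $\psi$ with $\Delta$. The result is a linear combination of the matrices $B^i\Phi_\Delta(B^j)B^l$ with $i+j+l\le D-2$. Apply (4.7), Hölder's inequality, and $\|T\|_{P,\tau}\ge1$.

For property 3, the case $\ell=0$ follows from property 2. By symmetry, assume that $1\le\ell\le P/2$. Then $F\,c_\ell(E)$ is a linear combination of boundedly many terms $\tau(\Phi_E(U_1)U_2)$, where
$$U_1=B^i\Gamma^{1/2}T^{\ell-1}\Gamma^{1/2}B^j,\qquad U_2=B^{i'}\Gamma^{1/2}T^{P-\ell-1}\Gamma^{1/2}B^{j'}.$$
All powers of $B$ here are less than $D$. By (4.7),
$$\|B^i\Gamma^{1/2}\|_{2P,\tau}^2=\|[B^{2i}]\|_{P,\tau}\le p^C.$$
It follows that $\|U_1\|_{P/\ell,\tau}\|U_2\|_{P/(P-\ell),\tau}\le p^CF$.

The map $\Phi_E\otimes\mathrm{id}$ has norm at most $2^{-\nu}$ on $L^2$, by (4.3), and at most $5$ on $L^\infty$. By Riesz–Thorin interpolation, its norm on $L^{P/\ell}$ is at most $5\cdot2^{-2\nu\ell/P}$. ∎

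### 4.4. Step 3: Changing the fast covariance

**Proposition 4.4 (Fast field).** Let $\alpha,\beta,\gamma\ge0$ with $\alpha+\beta+\gamma\le3$, and put $\Sigma_0=\alpha\Sigma+\beta\Sigma'$. Then
$$|\log F(\Sigma_0,\gamma\Sigma')-\log F(\Sigma_0,\gamma\Sigma)|\le C\delta^2P.$$

*Proof.* Consider the polynomial
$$f(u)=F(\Sigma_0,\gamma(\Sigma+uE))=\sum_jf_ju^j,$$
and set $J=\lceil p\Lambda^{-5}\rceil$. We claim that
$$\sum_{j>J}|f_j|\le\tfrac14.\tag{4.8}$$

Expand each $\psi(B_j)$ and apply Wick's formula. Then $f_j$ is a weighted sum of traces of diagrams with $j$ chords of type $E$. An $E$-chord between sites at distance $\ell$ carries the factor $K(\ell)$. Apart from these factors, the absolute weights of all diagrams sum to at most $2^{Cp\Lambda}$.

Fix a diagram with more than $J$ chords of type $E$. Set $r=\ell_0\Lambda^9$.

*Case 1: At least $J/2$ of the $E$-chords have $|\ell|\ge r$.* Each of them carries a factor of at most $2e^{-\Lambda^7/2}$. By Fact 2.1, the normalized trace of the diagram is at most $C^P$. The product is at most $e^{-p\Lambda^2/8}$.

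*Case 2: At least $J/2$ of the $E$-chords have $|\ell|<r$.* Put $w=4r=4p\Lambda^{11}/\nu$. For large $p$, we have $w\le P/2$ and $Dw\le k$. Cut the cycle into $\lceil P/w\rceil$ arcs of at most $w$ sites, and rotate the cuts uniformly. A chord with $|\ell|<r$ is cut with probability at most $1/2$. So some rotation leaves at least $J/4$ of the $E$-chords inside arcs.

Expand each cut $E$-chord as $\Sigma'-\Sigma$, which produces at most $2^{DP}$ terms. In each term, the arcs are windows, and the unnormalized trace is a contraction of their tensors. Every index is shared by two distinct tensors. By repeated use of Cauchy–Schwarz, the contraction is at most the product of the Frobenius norms. By (4.4), this product is at most
$$e^{2p(P/w+1)}L^{3DP}m^{-J/8}\le2^{Cp\nu\Lambda^{-11}}\,2^{-p\nu\Lambda^{-5}/2}\le e^{-p\Lambda^2}.$$

In both cases the gain outweighs $2^{Cp\Lambda}$, which proves (4.8).

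Since $f\ge1$ on $[0,1]$, its truncation to degree $J$ is within a factor of two of $f$ there. Property 3 gives $|(\log f)'|\le p^C$. Hence $f$ varies by a bounded factor on an interval of length $p^{-C}$ at either endpoint.

The Remez inequality [BE] states that a polynomial $g$ of degree $J$ obeys $\max_{[0,1]}|g|\le(4/h)^J\max_I|g|$ for every subinterval $I$ of length $h$. Apply it at each endpoint to obtain
$$|\log f(1)-\log f(0)|\le CJ\Lambda\le C\delta^2P.\qquad∎$$

### 4.5. Step 4: Exchanging the static covariance

We move from the pair $(\Sigma',0)$ to the pair $((1+2\delta)\Sigma,0)$ and bound each decrease of $\log F$.

First add the fast covariance $\delta\Sigma$. By properties 1 and 2, the loss is at most $C\delta a^{D-2}P$. Then repeat the following three moves $1/\delta$ times.

**Exchange.** Move linearly by
$$\Delta_0=\delta(\Sigma-\Sigma'),\qquad\Delta_1=\delta\big((1+\delta)\Sigma'-\Sigma\big).$$
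Writing $K=K(\ell)$, we have
$$\delta^{-1}(\Delta_0+K\Delta_1)=(1-K)\Sigma+\big((1+\delta)K-1\big)\Sigma'=\delta K\Sigma'-(1-K)E.$$

- For $0<|\ell|\le\ell_0$, the middle expression is a covariance by (4.5). These terms of (4.6) are nonnegative.
- For $|\ell|>\ell_0$, use the last expression and properties 1 and 3. The total loss is at most $p^C2^{-2\Lambda^2/\kappa}\le1$.
- For $\ell=0$, the argument of $c_0$ is $\delta^2\Sigma'$. The loss is at most $C\delta^2a^{D-2}P$.

**Reset.** The fast covariance is now $\delta(1+\delta)\Sigma'$. Replace it by $\delta(1+\delta)\Sigma$. By Proposition 4.4, the loss is at most $C\delta^2P$.

**Release.** Transfer $\delta^2\Sigma$ from the fast covariance to the static one. There is no loss, because $K(\ell)\le K(0)=1$.

After all repetitions, the pair is $((1+\delta)\Sigma,\delta\Sigma)$. Release the remaining fast covariance and divide by $P$ to reach
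$$\log\|\psi(A+X_{\Sigma'})\|_P\le\log\|\psi(A+\sqrt{1+2\delta}\,X_\Sigma)\|_P+C\delta a^{D-2}.\tag{4.9}$$
The same argument applies with $\Sigma$ and $\Sigma'$ interchanged.

It remains to bound $a$. Apply (4.9) to the polynomial $1+x^2$ at the even order $DP/2$. Its error term does not involve $a$, so $\|X_{\Sigma'}\|_{DP}\le C$. Hence $a\le C$. Finally, (2.1) removes the factor $\sqrt{1+2\delta}$ from both versions of (4.9), at cost $C\delta$. This proves Theorem 4.1. ∎

## 5. The generator: Proof of the main results

### 5.1. Construction

A *word of level $\nu$* has $2^\nu$ symbols of $8\nu$ bits each. Identify the symbols with elements of the field of order $2^{8\nu}$, and the indices $i$ with distinct elements of that field.

With $k$ as in (4.1), the *round of level $\nu$* draws three independent random functions, each with uniform and $k$-wise independent values:

- a hash function $h$ from the $2^\nu$ indices to $2^{\nu/2}$ buckets;
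- a shift $z$ from indices to symbols;
- a sampler $t$ from $\{0,1\}^{4\nu}$ to pairs of symbols.

It expands a word $y$ of level $\nu/2$ into a word $x$ of level $\nu$ by the rule
$$x_i=z(i)+s_0+s_1i,\qquad\text{where }(s_0,s_1)=t(y_{h(i)}).\tag{5.1}$$

Use one round for each power of two $\nu\in[\Lambda^{13},p]$. Their randomness is the outer seed. The inner seed produces a word at the bottom level with $p\Lambda$-wise independent uniform symbols. The generator expands this word to level $p$ and keeps the first $p$ bits of each symbol.

Implement bounded independence by random polynomials over finite fields. A round costs at most $25k\nu=50p\Lambda^{12}$ bits, and the inner seed costs at most $8p\Lambda^{14}$ bits. This gives the stated seed length and evaluation time.

### 5.2. Step 1: Sums with tiny variance

The next lemma shows that hashing increases the size of the summands by only a constant factor in each round.

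**Lemma 5.1 (Sparse sums).** Let $Q=q\Lambda\le p$. Let $V_i$ be centered, $2Q$-wise independent self-adjoint matrices with $\|\sum_i\mathbb EV_i^2\|\le\mu\le1$. Suppose that every sum of at most $q$ of them is a contraction. Then $\|\sum_iV_i\|$ is bounded by a universal constant, except with probability $2d(2Q)^{3Q}\mu^q$.

*Proof.* Put $y=\|\sum_iV_i\|$ and $v=\|\sum_iV_i^2\|^{1/2}$. Split the expansion of $(\sum_iV_i)^Q$ according to the number $j$ of distinct indices.

By Lemma 2.2, the part with $j\ge q$ has expected squared Frobenius norm at most $d(2Q)^{3Q}\mu^q$. Outside an event of this probability, it is a contraction.

For $j<q$, mark the first and last occurrence of each index. There are at most $Q^{2j}$ markings. Fix a marking and the distinct indices that fill it. Summing over the unmarked positions puts at each of them the sum of the $V_i$ over the set of indices whose marks surround that position. This factor is a contraction. Because we sum over a set, it remains a contraction when indices are allowed to coincide.

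Remove the distinctness constraint by Möbius inversion on partitions. The absolute coefficients sum to $j!$. In each unrestricted sum, an index with only one mark contributes a factor of at most $y$. By Fact 2.1, every other index contributes at most $v^2$. Therefore
$$y^Q\le1+p^{4q}\max(1,y,v)^{2q}.$$
Since $p^{4q}=16^Q$, we conclude that
$$y\le17^2\max(1,v)^{2/\Lambda}.\tag{5.2}$$

The matrices $(V_i^2-\mathbb EV_i^2)/q$ satisfy the same hypotheses, and the sum of their squares has norm at most $2v^2+2$. Applying (5.2) to them gives $v^2\le1+O(q)\max(1,v)$. Thus $v=O(p)$, and (5.2) gives $y=O(1)$. ∎

### 5.3. Step 2: One round

A *model of level $\nu$* is a function $A+\sum_iW_i(x_i)$ on words of level $\nu$, with centered summands. Let $\Sigma$ be its covariance for independent uniform symbols. Put $q=p\Lambda/\nu$. The *load* $R_\nu$ is the largest norm of a sum of at most $q$ summands, over all choices of symbols.

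**Proposition 5.2 (One round).** Suppose that $\|A\|\le2$, $\sigma^2(\Sigma)\le2$, and $R_\nu\le p^{-6}$. Substituting (5.1) gives a model of level $\nu/2$. Except with probability $6e^{-3p}$, its mean $A_+$, covariance $\Sigma_+$ and load satisfy
$$\|A_+-A\|\le2^{-\nu/2},\qquad\sigma^2(\Sigma_+)\le\sigma^2(\Sigma)+2^{-\nu},\qquad R_{\nu/2}\le C_0(R_\nu+2^{-\nu/8}).$$
On the same event, whenever $\|X_\Sigma\|_{DP}\le b$,
$$\Big|\log\|\psi(A_++X_{\Sigma_+})\|_P-\log\|\psi(A+X_\Sigma)\|_P\Big|\le C\Lambda^{-2}.\tag{5.3}$$

*Proof.* For a bucket $c$ and a pair $s=(s_0,s_1)$, define
$$U_c(s)=\sum_{h(i)=c}W_i(z(i)+s_0+s_1i),\qquad\Sigma(s)=\sum_cU_c(s)\otimes U_c(s).$$
For fixed $h,z$ and uniform $s$, the symbols are uniform and pairwise independent. So each $U_c$ is centered, and the average of $\Sigma(s)$ is exactly $\Sigma$.

*The load.* Fix a set $\mathcal C$ of at most $q/256$ buckets and pairs $(s^c)_{c\in\mathcal C}$. Over the randomness of $(h,z)$, the matrix
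$$(R_\nu+2^{-\nu/8})^{-1}\sum_{c\in\mathcal C}U_c(s^c)$$
is a sum over $i$ that satisfies Lemma 5.1 with $\mu=q2^{-\nu/4}$.

There are at most $2^{\nu q/14}$ choices of $\mathcal C$ and $(s^c)$. Since $\nu\ge\Lambda^{13}$, the total failure probability is at most $2^{-\nu q/8}\le e^{-3p}$. Any $2q$ buckets split into $O(1)$ such sets. Hence every sum of at most $2q$ bucket functions has norm $O(R_\nu+2^{-\nu/8})$.

*The individual covariances.* Fix $s$, and let $\epsilon_c$ be independent signs. Apply Jensen's inequality, and then Lemma 2.2 conditionally on $h$ and the signs:
$$\mathbb E\operatorname{tr}\Big(\sum_cU_c(s)^2\Big)^{k/2}\le\mathbb E\operatorname{tr}\Big(\sum_c\epsilon_cU_c(s)\Big)^k\le k^{2k}.$$
So $\sigma(\Sigma(s))\le L$ for all $s$, except with probability $2^{16\nu}d(k^2/L)^k\le e^{-3p}$.

*The sample.* Fix $h,z$ with these two properties. Let $\overline U_c$ be the average of $U_c$ over the $m$ values of $t$. By (4.2), every $\overline U_c$ has norm at most $2^{-\nu}$, except with total probability $e^{-3p}$.

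The new model has summands $U_c(t(y_c))-\overline U_c$, and
$$A_+=A+\sum_c\overline U_c,\qquad\Sigma_+=\Sigma'-\sum_c\overline U_c\otimes\overline U_c,$$
where $\Sigma'$ is the resampled covariance of Theorem 4.1. The three bounds follow.

Finally, $X_{\Sigma'}$ is distributed as $X_{\Sigma_+}$ plus an independent Gaussian matrix with $\sigma^2\le2^{-\nu}$. Theorem 4.1 and (2.1) now give (5.3). ∎

### 5.4. Step 3: The bottom level

We need ordinary moment universality for the last model. The proof is the cumulant method of [BvH], adapted to test polynomials.

**Lemma 5.3 (Independent summands).** Let $Y=A+\sum_iW_i$ have independent centered summands with $\|W_i\|\le p^{-6}$ and total covariance $\Sigma$. Suppose that $\|A\|\le2$, $\sigma^2(\Sigma)\le2$, and $\|X_\Sigma\|_{DP}\le b$. Then
$$\big|\log\|\psi(Y)\|_P-\log\|\psi(A+X_\Sigma)\|_P\big|\le C/p.$$

*Proof.* Put $Y_u=A+\sqrt u\sum_iW_i+\sqrt{1-u}\,X_\Sigma$ and $f=\operatorname{tr}\psi^P$. The moment–cumulant formula gives the finite expansion
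$$\frac{d}{du}\mathbb Ef(Y_u)=\sum_{j\ge3}\frac{u^{j/2-1}}{2(j-1)!}\sum_i\mathbb E\big\langle\operatorname{cum}_j(W_i),\mathrm D^jf(Y_u)\big\rangle.$$
The cumulant is a linear combination of tensors $\mathbb E\,W_i^{(1)}\otimes\cdots\otimes W_i^{(j)}$, whose factors are identical or independent copies of $W_i$. The absolute coefficients sum to at most $2^j(j-1)!$.

For $U_1,\dots,U_j$ independent of these copies and $\sum_l1/q_l=1$,
$$\Big|\sum_i\mathbb E\operatorname{tr}W_i^{(1)}U_1\cdots W_i^{(j)}U_j\Big|\le2p^{-6(j-2)}\prod_l\|U_l\|_{q_l}.$$
Fact 2.1 proves this when one exponent is $1$ and the others are infinite. Multilinear interpolation gives the remaining cases.

Let $a=1+\sup_u\|Y_u\|_{DP}$. In $\mathrm D^jf$, expand only those factors $\psi$ that are differentiated. The $j$th term is then at most
$$(CPa^D)^jp^{-6(j-2)}\,\mathbb Ef(Y_u).$$
If $a^D\le Cp$, these terms sum to at most $C\,\mathbb Ef(Y_u)$, and the conclusion follows.

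For $1+x^2$ at order $DP/2$, the condition holds because the matrix Bernstein inequality [T12] gives $a\le C\sqrt p$. That case yields $\|Y\|_{DP}\le C$. Hence $a\le C$, and the condition holds for $\psi$ too. ∎

### 5.5. Step 4: Proof of Theorem 1.2

Center the given summands and pad them to a model of level $p$. By (1.1),
$$\|A\|\le1,\qquad\sigma^2(\Sigma)\le1,\qquad\|X_\Sigma\|_{DP}\le C,\qquad R_p\le\Lambda p^{-C_1}.$$

Apply Proposition 5.2 successively, at most $\Lambda$ times. The bounds $\|A\|\le2$ and $\sigma^2\le2$ persist. Every load is at most
$$C_0^\Lambda\Lambda\big(p^{-C_1}+2^{-\Lambda^{13}/8}\big)\le p^{-6}$$
for a suitable universal $C_1$. The total failure probability is at most $6\Lambda e^{-3p}\le e^{-2p}$.

First use (5.3) for $1+x^2$ at order $DP/2$. As long as the corresponding logarithm stays within $1$ of its initial value, $\|X_\Sigma\|_{DP}$ is bounded by a constant $b$. Each round then changes the logarithm by at most $C\Lambda^{-2}$. The total change is at most $C/\Lambda<1$, so the bound $b$ holds at every level.

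Now sum (5.3) for $\psi$, and apply Lemma 5.3 to the bottom model. Its moment $\mathbb E\operatorname{tr}\psi^P$ is the same for independent symbols and for the inner seed, because $DP\le p\Lambda$. ∎

### 5.6. Step 5: From moments to individual outcomes

Moments exclude outliers. They do not immediately show that a typical outcome fills out the Gaussian spectrum. For that we apply a second analytic argument, this time to a noise parameter.

**Proposition 5.4 (Individual outcomes).** For every test polynomial $\psi$ and $\varepsilon>0$, there is $c>0$ with the following property. Assume (1.1), $\sigma_*\sqrt p\le c$, and $p\ge1/c$. With $M=\max_{\mathsf S(Z)}\psi$,
$$\mathbb P\big\{\big|\log\|\psi(\widehat Y)\|-\log M\big|>\varepsilon\big\}\le2e^{-2p}.$$

*Proof.* We choose constants in this order: a small $\gamma$, a small $\alpha$, an integer $\kappa\ge4/\alpha$, and a small $c$. Put $P=\kappa p$.

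Gaussian concentration of the eigenvalues, together with $d^{1/P}\le e^{1/\kappa}$, shows that $\log\|\psi(Z)\|_P$ and $\log\|\psi(Z)\|_{2P}$ are within $\alpha$ of $\log M$. It also gives $\|Z\|_{DP}\le2$.

Fix a good outer seed. Regard $\widehat Y$ as a function of the bottom word $y$, and set $f(y)=\operatorname{tr}\psi(\widehat Y(y))^P$. Theorem 1.2 gives
$$\big|P^{-1}\log\mathbb Ef-\log M\big|\le2\alpha,\qquad\mathbb Ef^2\le e^{8\alpha P}(\mathbb Ef)^2.\tag{5.4}$$
By Markov's inequality, $\|\psi(\widehat Y)\|^P\le df\le e^{4p}\mathbb Ef$, except with probability $e^{-3p}$. This proves the upper bound.

For the lower bound, let $f_j$ be the degree-$j$ part of the Efron–Stein decomposition of $f$ under independent symbols. Define
$$g_y(\rho)=\sum_{j\le DP}\rho^jf_j(y).$$
Then $g_y(0)=\mathbb Ef$. For $\rho\in[0,1]$, we have $g_y(\rho)=\mathbb E[f(y^\rho)\mid y]$, where $y^\rho$ resamples each symbol independently with probability $1-\rho$.

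Since $2DP\le p\Lambda$, the identity $\mathbb E\sum_jf_j^2=\mathbb Ef^2$ also holds for the inner seed. By (5.4), Markov's inequality and Cauchy–Schwarz, except with probability $e^{-3p}$,
$$\max_{|\rho|\le1}|g_y(\rho)|\le e^{5\alpha P}\,\mathbb Ef,\tag{5.5}$$
where $\rho$ ranges over complex numbers.

Next we bound $g_y$ on $I=[1-\gamma,1]$. Keep each centered bottom summand independently with probability $\gamma$. The resulting sum has $\gamma$ times the bottom covariance. By Section 5.5 and $\|Z\|_{DP}\le2$, the centered Gaussian matrix with the bottom covariance has $\|\cdot\|_{DP}$ norm bounded by a universal constant. Lemma 5.3, applied with $1+x^2/\gamma$, therefore bounds the $\|\cdot\|_{DP}$ norm of the thinned sum by $O(\sqrt\gamma)$. Jensen's inequality extends this bound to smaller keeping probabilities. Hence
$$\|\widehat Y(y^\rho)-\widehat Y(y)\|_{DP}=O(\sqrt\gamma)\quad\text{for }\rho\in I.$$

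Take a uniform grid of $O((DP)^2)$ points in $I$. By Markov's inequality, the same bound holds conditionally on $y$ at all grid points, and $\|\widehat Y(y)\|=O(1)$, except with probability $Cp^2e^{-3p}$. The implied constants are universal.

By (2.1), $g_y(\rho)\le e^{C(\psi)\sqrt\gamma P}f(y)$ on the grid. The Markov brothers' inequality [BE] bounds the maximum of $g_y$ on $I$ by twice its maximum on a sufficiently fine grid of this size. Thus
$$\max_I|g_y|\le2e^{C(\psi)\sqrt\gamma P}f(y).\tag{5.6}$$

Let $\omega=\omega(\gamma)>0$ be the harmonic measure of $I$, seen from $0$, in the unit disk slit along $I$. Since $\log|g_y|$ is subharmonic,
$$\log|g_y(0)|\le\omega\log\max_I|g_y|+(1-\omega)\log\max_{|\rho|\le1}|g_y|.$$
Insert (5.5) and (5.6) to obtain
$$\log f(y)\ge\log\mathbb Ef-C(\psi)\sqrt\gamma\,P-5\alpha P/\omega-\log2.$$
Since $\|\psi(\widehat Y)\|^P\ge f(y)$, the lower bound follows from (5.4) by taking $\gamma$ and then $\alpha$ small. ∎

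### 5.7. Step 6: Proof of Theorem 1.1

Assume that $\varepsilon<1$. For each $u\in\varepsilon\mathbb Z\cap[-3,3]$, the Weierstrass theorem provides a test polynomial $\psi_u$, equal to one plus a square, such that

- $\psi_u\ge4$ on $[u-\varepsilon,u+\varepsilon]$;
- $\psi_u\le2$ on $[-4,4]\setminus[u-2\varepsilon,u+2\varepsilon]$.

Choose $c\le1$ so that Proposition 5.4 holds with accuracy $1/10$ for these polynomials and for $1+x^2$. Unless the model is identically zero, rescale it so that
$$\mathbb E\|Z\|+c^{-1}\sigma_*\sqrt p+Rp^{C_1}=1.$$
For large $p$, all these finitely many estimates hold together with probability at least $1-e^{-p}$.

We have $\mathsf S(Z)\subset[-1,1]$, and the estimate for $1+x^2$ gives $\operatorname{sp}(\widehat Y)\subset[-2,2]$. Take a point in either set, and a grid point $u$ within $\varepsilon$ of it. The maximum of $\psi_u$ on that set is at least $4$, so its maximum on the other set exceeds $2$. The other set thus has a point within $2\varepsilon$ of $u$.

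Hence the Hausdorff distance is at most $3\varepsilon$. Undo the scaling and replace $\varepsilon$ by $\varepsilon/3$. ∎
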